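\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\cla}{\mathcal{A}}
\newcommand{\clk}{\mathcal{K}}
\newcommand{\bbz}{\mathbb{Z}}
\newcommand{\bbq}{\mathbb{Q}}
\newcommand{\bl}{B\ell}
\newcommand{\G}{\Gamma}
\newcommand{\gtop}{g_4^{\mathrm{top}}}

\title{Deciding whether a knot is slice is NP--hard}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 57K10; Secondary 57N70, 68Q17}
\keywords{Knot, Concordance, Splitting, von Neumann rho--invariant, NP--hardness}

\begin{document}

\begin{abstract}
We prove that it is NP--hard to decide whether a knot in the 3--sphere is slice, in either the smooth or the topological category. In fact, for every $\varepsilon>0$ it is NP--hard to tell whether a diagram with $c$ crossings represents a ribbon knot or a knot of topological 4--genus at least $c^{1-\varepsilon}$. The proof uses the splitting of submodules of Alexander modules under connected sum, which turns a von Neumann $\rho$--invariant into a count of violated constraints. As applications, we show that it is NP--hard to decide whether a closed 3--manifold embeds in the 4--sphere, and that sliceness remains NP--hard for genus one knots arbitrarily deep in the Cochran--Orr--Teichner filtration.
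\end{abstract}

\maketitle

\section{Introduction}

A knot $K$ in $S^3$ is \emph{topologically slice} if it is the boundary of a locally flat disk in $D^4$. It is \emph{smoothly slice} if the disk can be taken smooth, and \emph{ribbon} if in addition the radius function has no local maximum in the interior of the disk. It is \emph{doubly slice} if it is the transverse intersection of an unknotted 2--sphere in $S^4$ with the equator. In each category, two knots $K$ and $J$ are \emph{concordant} when $K\#(-J)$ is slice, and the concordance classes form a group. We write $\gtop(K)$ for the least genus of a locally flat oriented surface in $D^4$ bounded by $K$, and $M_K$ for the 0--surgery on $K$.

No algorithm is known that decides whether a knot is slice, ribbon or doubly slice. What we have are obstructions. Levine's obstruction \cite{lev69} is a condition on the Seifert form. Those of Casson and Gordon \cite{cg86} and of Cochran, Orr and Teichner \cite{cot03} say that a slice knot has \emph{some} self-annihilating submodule, for a suitable linking form, on which certain signatures vanish. A knot can have exponentially many such submodules. One may ask whether the search through them is a defect of the method, or whether sliceness is itself computationally hard.

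Several neighboring problems are known to be hard. Agol, Hass and Thurston \cite{aht06} proved that bounding the genus of a knot in an arbitrary 3--manifold is NP--complete. For knots in $S^3$, however, the genus problem lies in both NP and co-NP \cite{aht06, lac21}. Kuperberg and Samperton \cite{ks21} proved that coloring invariants of knots are often intractable. The work closest to ours is that of de Mesmay, Rieck, Sedgwick and Tancer \cite{mrst21}, who showed that the 4--ball Euler characteristic, the slicing number and the 4--dimensional clasp number of a \emph{link} are NP--hard to compute; see also Koenig and Tsvietkova \cite{kt21}. Those reductions use links with an unbounded number of components and ask whether an invariant is below a threshold given in the input. They leave open the case of knots, and in particular the question of whether it is NP--hard to recognize slice knots. In this paper we answer that question.

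Our starting point is the work of S.-G.~Kim and T.~Kim \cite{kk08, kk14} on splittings of $\rho$--invariants, which extends theorems of Levine \cite{lev69} and S.-G.~Kim \cite{kim05} about knots with coprime Alexander polynomials. They showed that the Cochran--Orr--Teichner obstruction of a connected sum can be analyzed one summand at a time, provided that the self-annihilating submodules split. To carry this to higher orders they used representations that are abelian on a summand, for which the higher-order Alexander module and Blanchfield form of that summand are induced from the classical ones.

We use splitting to store information. Take a connected sum of $n$ genus one ribbon knots with pairwise coprime Alexander polynomials, each having two self-annihilating submodules. Every self-annihilating submodule of the sum splits, so it amounts to $n$ independent binary choices. We then tie the bands of different summands together, without changing the Seifert form, so that the $\rho$--invariant counts the constraints that these choices violate. If some choice violates no constraint, we construct a ribbon disk.

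Given two mutually exclusive properties (a) and (b) of knot diagrams, we say that it is \emph{NP--hard to distinguish} them if there is a polynomial time map from the instances of an NP--complete problem to diagrams which sends positive instances to (a) and negative instances to (b). Our main result is the following.

\begin{thm}\label{main}
Let $0<\varepsilon<1$. For a diagram with $c$ crossings of a knot $K$ in $S^3$, it is NP--hard to distinguish the following two cases.
\begin{itemize}
\item[(a)] The knot $K$ is ribbon and smoothly doubly slice.
\item[(b)] The knot $K$ has infinite order in the topological concordance group, and $\gtop(K)\ge c^{1-\varepsilon}$.
\end{itemize}
\end{thm}

\noindent The 4--genus never exceeds $c/2$, so the exponent is the best possible. Unless $\mathrm{P}=\mathrm{NP}$, no polynomial time algorithm estimates the smooth or the topological 4--genus with additive error less than $\frac12c^{1-\varepsilon}$.

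The same knots give the following corollary.

\begin{cor}\label{cor:problems}
Each of the following problems is NP--hard, in both the smooth and the topological category.
\begin{enumerate}
\item Is a given knot slice? Is it doubly slice? Does it have finite order in the concordance group?
\item Are two given knots concordant?
\item Does a given closed triangulated 3--manifold embed in $S^4$?
\item Are two given closed triangulated 3--manifolds homology cobordant?
\end{enumerate}
It is also NP--hard to decide whether a given knot is ribbon.
\end{cor}

\noindent Topological embeddings are understood to be locally flat. Problem (3) was studied experimentally by Budney and Burton \cite{bb22}. Matou\v{s}ek, Tancer and Wagner \cite{mtw11} proved NP--hardness of embeddability in $\mathbb{R}^4$ for simplicial complexes; in (3) the input is required to be a closed manifold.

The knots in Theorem~\ref{main} have large genus, and they are detected by metabelian representations. Neither feature is the source of the difficulty. Recall that Cochran, Orr and Teichner \cite{cot03} filtered the concordance group by the subgroups of \emph{$(h)$--solvable} knots, and that the Casson--Gordon invariants vanish on $(2)$--solvable knots. Using higher-order Alexander modules, we prove the following.

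\begin{thm}\label{thm:deep}
Let $h$ be a positive integer. Among $(h)$--solvable knots of genus one with Alexander polynomial $2t^2-5t+2$, it is NP--hard to distinguish the ribbon knots from the knots that are not topologically slice in any rational homology 4--ball.
\end{thm}

Besides splitting, we borrow several ideas. Our construction is modeled on the links of \cite{mrst21}, in which Hopf links represent variables and Borromean rings represent clauses. The cancellation of two infections by $J$ and $-J$ was exploited by Cochran and Davis \cite{cd15}. The passage from the number of generators of a module to a genus bound is due to Gilmer \cite{gil82} and, for $\rho$--invariants, to Cha \cite{cha08}. The 4--manifold used for Theorem~\ref{thm:deep} comes from Cochran, Harvey and Leidy \cite{chl09}. The new ingredient is a family of infections whose total contribution to the $\rho$--invariant is computed by inclusion--exclusion, and which cancels geometrically as soon as one band is removed.

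Our results are lower bounds only, and they do not settle whether sliceness is decidable. We also do not know whether smooth sliceness is NP--hard among topologically slice knots.

Section~\ref{sec:preliminaries} collects the facts we need about $\rho$--invariants and Blanchfield forms. In Section~\ref{sec:splitting} we construct the knots and prove Theorem~\ref{main} and Corollary~\ref{cor:problems}. The genus one examples of Theorem~\ref{thm:deep} are treated in Section~\ref{sec:examples}. Manifolds are compact and oriented, 4--manifolds are topological unless stated otherwise, and $NK$ denotes the connected sum of $N$ copies of $K$.

\section{Preliminaries}\label{sec:preliminaries}

The material in this section is known. We state it in the form in which it will be used.

\subsection{Infection and von Neumann $\rho$--invariants}

Let $L$ be a link, let $\eta_1,\ldots,\eta_k$ be a trivial link in its complement, and let $J_1,\ldots,J_k$ be knots. Replace a tubular neighborhood of each $\eta_i$ by the exterior of $J_i$, gluing the meridian and longitude of $J_i$ to the longitude and meridian of $\eta_i$. The ambient manifold is again $S^3$, and the image $L(\eta_i;J_i)$ of $L$ is the result of \emph{infection}. Equivalently, the strands that pass through a spanning disk of $\eta_i$ are tied into $J_i$ with zero framing.

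Infection preserves linking numbers. Infection by $J$ and $J'$ along two parallel curves is the same as infection by $J\#J'$ along one of them. If $L$ is a ribbon link and the $J_i$ are ribbon knots, then $L(\eta_i;J_i)$ is a ribbon link. Indeed, parallel copies of the band moves and deaths that turn $J_i$ into the unknot undo the $i$-th infection.

A group $\G$ is \emph{PTFA} if it has a finite normal series with torsion-free abelian quotients. Then $\bbq\G$ has a skew field of quotients, which we denote by $\clk$. For a closed 3--manifold $M$ and a homomorphism $\phi\colon\pi_1(M)\to\G$, we write $\rho(M,\phi)$ for the von Neumann $\rho$--invariant. For a knot $J$, let $\rho_0(J)$ be the integral of its Levine--Tristram signature function over the circle of length one. It is additive and changes sign under mirror image, and one of the two trefoils has $\rho_0=4/3$.

\begin{thm}\label{thm:rho}
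Let $\G$ be a PTFA group.
\begin{enumerate}
\item \cite[Section 5]{cot03} Let $Z$ be a 4--manifold and $\phi\colon\pi_1(Z)\to\G$ a homomorphism. If the intersection forms on $H_2(Z;\bbq)$ and $H_2(Z;\clk)$ are zero, then the $\rho$--invariants of the components of $\partial Z$ add up to zero.
\item \cite[Proposition 2.11]{cot03} If $\phi\colon\pi_1(M_K)\to\G$ is nontrivial, then $H_1(M_K;\clk)=0$.
\item \cite[Theorem 1.1, Proposition 2.1]{cha08} If $V$ is a connected 4--manifold with $\partial V=M_K$ and $\phi\colon\pi_1(V)\to\G$ is a homomorphism, then
\[
\dim_\clk H_2(V;\clk)\le b_2(V)\quad\text{and}\quad|\rho(M_K,\phi)|\le 2b_2(V).
\]
\item \cite[Theorem 1.9]{cha16} There is a universal positive integer $c_0$ such that $|\rho(M_K,\phi)|\le c_0r$ for every knot $K$ having a diagram with $r$ crossings and every homomorphism $\phi$ on $\pi_1(M_K)$.
\item \cite[Proposition 3.2]{cot04}, \cite[Lemma 2.3]{chl09} Let $K=R(\eta_i;J_i)$ for a knot $R$, and let $\psi\colon\pi_1(M_K)\to\G$ have abelian image on the exterior of each $J_i$. Then $\psi$ induces a homomorphism $\psi_R\colon\pi_1(M_R)\to\G$, and
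\[
\rho(M_K,\psi)=\rho(M_R,\psi_R)+\sum\rho_0(J_i),
\]
where the sum is over those $i$ for which $\psi$ is nontrivial on the longitude of $\eta_i$.
\end{enumerate}
\end{thm}

\subsection{Alexander modules and Blanchfield forms}

Let $\Lambda=\bbq[t^{\pm1}]$. For a knot $K$, let $\cla^K=H_1(M_K;\Lambda)$ be the rational Alexander module and $\bl\colon\cla^K\times\cla^K\to\bbq(t)/\Lambda$ the Blanchfield form. This form is nonsingular, and it is determined by a Seifert matrix of $K$. For a submodule $Q$, we write $Q^\perp$ for its annihilator with respect to $\bl$.

Let $G=\pi_1(M_K)$, so that $\cla^K=(G^{(1)}/G^{(2)})\otimes\bbq$, where $G^{(j)}$ is the derived series. We call a homomorphism $\psi$ from $G$ to a PTFA group a \emph{metabelian representation} if $\psi(G^{(2)})=1$. In that case $\psi(G^{(1)})$ is torsion-free abelian, and the kernel of the induced map $\cla^K\to\psi(G^{(1)})\otimes\bbq$ is a $\Lambda$--submodule. We call it the \emph{kernel submodule} of $\psi$. An element of $G^{(1)}$ is killed by $\psi$ if and only if its class lies in the kernel submodule.

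Let $Z$ be a connected 4--manifold and $\phi\colon\pi_1(Z)\to\G$ an epimorphism onto a PTFA group. We define $\G^+$ to be the quotient of $\pi_1(Z)$ by the kernel of the map
\[
\ker\phi\longrightarrow H_1(\ker\phi;\bbq)=H_1(Z;\bbq\G),
\]
and we let $\phi^+\colon\pi_1(Z)\to\G^+$ be the projection. The group $\G^+$ is an extension of $\G$ by a torsion-free abelian group, so it is PTFA.

Suppose that $M_K$ is a component of $\partial Z$ on which $\phi$ has nontrivial abelian image. This image is infinite cyclic, generated by the image of a meridian. It gives an embedding $\Lambda\subset\bbq\G$, over which $\bbq\G$ is a free module. Hence the higher-order Alexander module is induced from the classical one:
\[
H_1(M_K;\bbq\G)=\cla^K\otimes_\Lambda\bbq\G .
\]
This is the situation of the abelian summand in \cite{kk14}. The next lemma is a version of \cite[Theorem 4.4]{cot03}, \cite[Theorem 6.3]{chl09} and \cite[Section 3]{cha08}.

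\begin{lem}\label{lem:kernel}
In this situation, let $Q$ be the kernel of the map $\cla^K\to H_1(Z;\bbq\G)$ induced by $x\mapsto x\otimes1$. Then the following hold.
\begin{enumerate}
\item The restriction of $\phi^+$ to $\pi_1(M_K)$ is a metabelian representation with kernel submodule $Q$.
\item If the intersection form on $H_2(Z;\clk)$ is zero, then $Q\subset Q^\perp$.
\item If $\partial Z=M_K$, $\G=\bbz$, and $\phi$ restricts to the abelianization of $\pi_1(M_K)$, then $Q/(Q\cap Q^\perp)$ can be generated by $b_2(Z)$ elements.
\end{enumerate}
\end{lem}

\begin{proof}
Statement (1) follows from the definitions, since $\pi_1(M_K)^{(1)}$ maps into $\ker\phi$.

Let $x,y\in Q$, and choose $X,Y\in H_2(Z,M_K;\bbq\G)$ with boundaries $x\otimes1$ and $y\otimes1$. Since $H_*(M_K;\clk)=0$, these determine classes $\hat X,\hat Y\in H_2(Z;\clk)$. Let $\lambda$ be the intersection form on $H_2(Z;\clk)$. We claim that
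\begin{equation}\label{eq:linking}
\lambda(\hat X,\hat Y)=0\quad\Longrightarrow\quad\bl(x,y)=0.
\end{equation}

Represent $x$ and $y$ by disjoint cycles with coefficients in $\Lambda$. Represent $X$ and $Y$ by chains with these boundaries that are products in a collar of $M_K$. (General position is available, since $Z$ is smoothable away from a point.) Let $\Delta$ be the symmetrized Alexander polynomial, and choose 2--chains $d$ and $e$ in $M_K$, with coefficients in $\Lambda$, such that $\partial d=x\Delta$ and $\partial e=y\Delta$. Then $\hat X$ and $\hat Y$ are represented by $X-d\Delta^{-1}$ and $Y-e\Delta^{-1}$.

Push the first of these cycles into the interior along the collar. It then misses $e$. The intersections of $X$ with $Y$ contribute an element of $\bbq\G$. The intersections of $d$ with $Y$ contribute $\pm\Delta^{-1}(d\cdot y)\in\bbq(t)$, which represents $\pm\bl(x,y)$. Thus if $\lambda(\hat X,\hat Y)=0$, this rational function lies in $\bbq\G$. Since $\Lambda$ is a direct summand of the $\Lambda$--module $\bbq\G$, we have $\bbq(t)\cap\bbq\G=\Lambda$. This proves \eqref{eq:linking}, and (2) follows.

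For (3), note that $Q$ is the image of $H_2(Z,M_K;\Lambda)$ under the boundary map. This module has rank at most $b_2(Z)$ by Theorem~\ref{thm:rho}(3). If $X$ is a torsion element of it, then $\hat X=0$, so $\partial X\in Q^\perp$ by \eqref{eq:linking}. Therefore $Q/(Q\cap Q^\perp)$ is a quotient of $H_2(Z,M_K;\Lambda)$ modulo torsion, which is free of rank at most $b_2(Z)$.
\end{proof}

\subsection{Bounding 4--manifolds}

\begin{defn}
For a knot $K$, let $\beta(K)$ be the least value of $b_2(V)$ among the connected 4--manifolds $V$ with $\partial V=M_K$ such that the abelianization $\pi_1(M_K)\to\bbz$ extends to $\pi_1(V)$.
\end{defn}

\begin{lem}\label{lem:beta}
We have $\beta(K)\le 2\gtop(K)$. If $M_K$ has a locally flat embedding in $S^4$, or is topologically homology cobordant to $S^1\times S^2$, then $\beta(K)=0$.
\end{lem}

\begin{proof}
The inequality is \cite[Proposition 1.2]{cha08}, applied to the trace of the 0--surgery on $K$.

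If $M_K$ separates $S^4$ into $V$ and $V'$, then $H_1(M_K)\cong H_1(V)\oplus H_1(V')$. We may therefore assume that $H_1(M_K)\to H_1(V)$ is an isomorphism and $H_1(V')=0$. By Alexander duality, $H_2(V)\cong H^1(V')=0$. Finally, a homology cobordism to $S^1\times S^2$ can be capped off with $S^1\times D^3$, which gives a manifold $V$ with the same properties.
\end{proof}

\subsection{Colorings of hypergraphs}

By a \emph{hypergraph} $H$ we mean a collection of subsets of $\{1,\ldots,n\}$, called \emph{edges}, each having two or three elements, whose union is $\{1,\ldots,n\}$. A \emph{coloring} is a function $\chi\colon\{1,\ldots,n\}\to\{+,-\}$. It is \emph{proper} if it is not constant on any edge. If $\chi$ is proper, then so is $-\chi$.

\begin{thm}\cite{lov73}, \cite[Problem SP4]{gj79}\label{thm:lovasz}
It is NP--complete to decide whether a hypergraph has a proper coloring.
\end{thm}

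\section{Splitting of $\rho$--invariants and sliceness}\label{sec:splitting}

In this section we associate a knot to each hypergraph. We show that it is ribbon when the hypergraph has a proper coloring, and that its multiples have large 4--genus otherwise.

\subsection{The knot of a hypergraph}\label{subsec:construction}

Let $H$ be a hypergraph on $\{1,\ldots,n\}$. For each $i$, let $F_i$ be a genus one surface in $S^3$ consisting of a disk and two bands. We take each band to be unknotted and untwisted, and we let the two bands wind around each other so that the Seifert matrix with respect to their cores is
\[
\begin{pmatrix}0&i+1\\ i&0\end{pmatrix}.
\]
We label the bands $(i,+)$ and $(i,-)$, and put $R_i=\partial F_i$. Let $F$ be the boundary connected sum of $F_1,\ldots,F_n$, and let $R=\partial F=R_1\#\cdots\#R_n$. Draw $F$ with $O(n^2)$ crossings, and let $r$ be the number of crossings in the resulting diagram of $R$. We put
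\[
B=c_0r,
\]
where $c_0$ is the constant in Theorem~\ref{thm:rho}(4).

For a coloring $\chi$, let $L_\chi$ be the link formed by the cores of the bands $(i,\chi(i))$. It is a trivial link, and the Seifert form vanishes on it. A \emph{constraint} is a set of bands of the form
\[
C=\{(i,s)\mid i\in e\},
\]
where $e$ is an edge and $s\in\{+,-\}$. Thus $\chi$ is proper if and only if every constraint contains a band whose core is not a component of $L_\chi$.

For each constraint $C$, choose a ball $D^2\times[0,1]$ in $S^3$ that meets $F$ in strips $\sigma_u\times[0,1]$, one for each $u\in C$. Here $\sigma_u\times[0,1]$ is a segment of the band $u$, and the $\sigma_u$ are very short intervals placed at distinct vertices of a triangle in $D^2$. We choose the balls to be disjoint. They can be obtained as neighborhoods of trees joining the bands, and the choice of trees will not matter.

Fix a small $\delta>0$. For each nonempty subset $S\subset C$, consider the boundary of the $|S|\delta$--neighborhood of the convex hull of $\bigcup_{u\in S}\sigma_u$. Place this curve in a level $D^2\times\{t_S\}$, using different levels for different $S$, and call it $\eta_{C,S}$. There are three or seven such curves in each ball. They are disjoint from $F$, and they bound disjoint level disks, so together they form a trivial link.

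\begin{defn}\label{def:knot}
Let $k\ge 2B$ be an integer. Let $J$ be the connected sum of $k$ copies of the trefoil with $\rho_0=4/3$, and put $\theta=\rho_0(J)=4k/3$. The knot $K(H,k)$ is obtained from $R$ by infection along all the curves $\eta_{C,S}$, using $J$ when $|S|$ is odd and $-J$ when $|S|$ is even.
\end{defn}

Since $J$ is reversible, the orientations of the curves play no role. The infection carries $F$ to a Seifert surface $F'$ for $K(H,k)$ with the same Seifert matrix, and we keep the same labels for its bands.

\begin{lem}\label{lem:time}
A diagram of $K(H,k)$ can be computed in time polynomial in $k$ and the size of $H$.
\end{lem}

\begin{proof}
Draw each tree with a bounded number of straight segments, passing over $F$ and over the trees drawn before it. Drag a piece of each band along its tree into a small box. This adds polynomially many crossings. Inside each box, the infection inserts a product of at most seven tangles on at most six strands. Each tangle is formed by tying parallel strands into $J$ or $-J$ and correcting the framing, so it has an explicit diagram with $O(k)$ crossings.
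\end{proof}

\begin{prop}\label{prop:ribbon}
If $H$ has a proper coloring, then $K(H,k)$ is ribbon and smoothly doubly slice.
\end{prop}

\begin{proof}
Let $\chi$ be a proper coloring, and let $L'_\chi\subset F'$ be the result of infecting $L_\chi$. We first show that $L'_\chi$ is a ribbon link.

Let $C$ be a constraint, and choose a band $u\in C$ whose core is not in $L_\chi$. The curve $\eta_{C,\{u\}}$ bounds a level disk disjoint from $L_\chi$ and from the other curves, so infection along it does not change the link. The remaining curves come in pairs $\eta_{C,S}$, $\eta_{C,S\cup\{u\}}$, where $S$ is a nonempty subset of $C-\{u\}$. The annulus between the projections of these two curves to $D^2$ contains $\sigma_u$ and misses the other intervals. So we can isotope $\eta_{C,S\cup\{u\}}$, within its level and in the complement of $L_\chi$, until it has the same projection as $\eta_{C,S}$.

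Since $C-\{u\}$ has at most two elements, the curves $\eta_{C,S}$ with $S\subset C-\{u\}$ have pairwise disjoint projections. Hence the pairs now cobound disjoint vertical annuli that miss $L_\chi$. In each pair, one curve is infected by $J$ and the other by $-J$. Doing this in every ball, we see that $L'_\chi$ is obtained from the trivial link $L_\chi$ by infections with the ribbon knot $J\#(-J)$. Therefore $L'_\chi$ is ribbon.

Cutting $F'$ along $L'_\chi$ gives a connected planar surface. Its boundary consists of $K(H,k)$ and two zero-framed parallel copies of $L'_\chi$. These parallel copies form a ribbon link, and the planar surface exhibits $K(H,k)$ as a band sum of its $2n$ components along $2n-1$ bands. So $K(H,k)$ is ribbon.

The coloring $-\chi$ is also proper, so $L'_{-\chi}$ is ribbon as well. Consider $F'\times[-1,1]$ in a collar $S^3\times[-1,1]$ of the equator of $S^4$. Attach to it thickened slice disks for $L'_\chi\times\{1\}$ in the upper 4--ball, and thickened slice disks for $L'_{-\chi}\times\{-1\}$ in the lower one. This is possible because the surface framings are zero. The handlebody $F'\times[-1,1]$ has one 1--handle for each band, and each is canceled by the 2--handle attached along the core of that band. We obtain a smoothly embedded 3--ball. Its boundary is an unknotted 2--sphere that meets the equator transversely in $K(H,k)$.
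\end{proof}

\subsection{Splitting of submodules and of $\rho$--invariants}

Let $K=K(H,k)$ and $N\ge1$. The knot $NK$ bounds the boundary connected sum of $N$ copies of $F'$. From its Seifert matrix we obtain an orthogonal decomposition
\begin{equation}\label{eq:split}
\cla^{NK}=\bigoplus_{j=1}^N\bigoplus_{i=1}^n\cla_{i,j},\qquad
\cla_{i,j}\cong\cla^{R_i}\cong\frac{\Lambda}{(it-(i+1))}\oplus\frac{\Lambda}{((i+1)t-i)}.
\end{equation}
The form $\bl$ is nonsingular on each $\cla_{i,j}$.

Fix a lift of the complement of the Seifert surface to the infinite cyclic cover. A curve in this complement then determines an element of $\cla^{NK}$, which depends only on its linking numbers with the cores of the bands. For a band $u$, let $\gamma_u$ be the class of a meridian of $u$. The two summands of $\cla_{i,j}$ in \eqref{eq:split} are generated by the classes $\gamma_u$ of the two bands of the $j$-th copy of $F_i$. So each $\gamma_u$ is an eigenvector of $t$, with eigenvalue $(i+1)/i$ or $i/(i+1)$. Within one copy of $F'$, these $2n$ eigenvalues are distinct.

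Given a submodule $Q\subset\cla^{NK}$, we say that a band $u$ is \emph{dead} if $\gamma_u\in Q$, and \emph{alive} otherwise. We say that a constraint in one of the $N$ copies is \emph{violated} if all of its bands are alive.

\begin{thm}\label{thm:count}
Let $\psi$ be a metabelian representation of $\pi_1(M_{NK})$ with kernel submodule $Q$, and let $m$ be the total number of violated constraints. Then the following hold.
\begin{enumerate}
\item $|\rho(M_{NK},\psi)-m\theta|\le NB$.
\item If $H$ has no proper coloring, then $m$ is at least the number of indices $j$ such that none of $\cla_{1,j},\ldots,\cla_{n,j}$ is contained in $Q$.
\end{enumerate}
\end{thm}

\begin{proof}
The knot $NK$ is obtained from $NR$ by infection along $N$ copies of the curves $\eta_{C,S}$. The group of each companion knot is normally generated by its meridian, which is the longitude of an infection curve and is null-homologous in $M_{NK}$. So $\psi$ has abelian image on each companion exterior, and Theorem~\ref{thm:rho}(5) applies. The term coming from $M_{NR}$ has absolute value at most $c_0Nr=NB$ by Theorem~\ref{thm:rho}(4). It remains to show that the other terms add up to $m\theta$.

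Fix a constraint $C$ in one of the copies, and let $D\subset C$ be the set of its dead bands. The longitude of $\eta_{C,S}$ links the core of each band in $S$ once, and it has linking number zero with the other cores. Its class in $\cla^{NK}$ is therefore $\sum_{u\in S}\pm\gamma_u$. The terms of this sum are eigenvectors of $t$ with distinct eigenvalues, and $Q$ is invariant under $t$. So the sum lies in $Q$ if and only if each term does. In other words, $\psi$ kills the longitude of $\eta_{C,S}$ if and only if $S\subset D$.

It follows that the contribution of $C$ is
\[
\theta\sum_{S\subset C,\ S\not\subset D}(-1)^{|S|+1}
=\theta\Bigl(\sum_{S\subset D}(-1)^{|S|}-\sum_{S\subset C}(-1)^{|S|}\Bigr).
\]
On the right, the empty set is included in both sums. The second sum is zero. The first is $1$ if $D$ is empty and $0$ otherwise. So $C$ contributes $\theta$ if it is violated and $0$ if it is not. This proves (1).

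For (2), suppose that no $\cla_{i,j}$ with the given index $j$ is contained in $Q$. Then for each $i$ we can choose a sign $\chi(i)$ such that the band $(i,\chi(i))$ of the $j$-th copy is alive. The coloring $\chi$ is not proper, so it takes a constant value $s$ on some edge $e$. The constraint $\{(i,s)\mid i\in e\}$ in the $j$-th copy is then violated.
\end{proof}

\begin{thm}\label{thm:genus}
If $H$ has no proper coloring, then $\beta(NK)\ge N/(2n+2)$ for all $N\ge1$.
\end{thm}

\begin{proof}
Let $V$ be a connected 4--manifold with boundary $M_{NK}$, and let $\phi\colon\pi_1(V)\to\bbz$ extend the abelianization. Put $b=b_2(V)$, and let $Q$ be the kernel of $\cla^{NK}\to H_1(V;\Lambda)$.

For each $i$, let $d_i$ be the number of indices $j$ with $\cla_{i,j}\subset Q$. The sum of these $\cla_{i,j}$ is a submodule of $Q$ on which $\bl$ is nonsingular. It therefore meets $Q^\perp$ trivially, and so it embeds in $Q/(Q\cap Q^\perp)$. By Lemma~\ref{lem:kernel}(3), the latter module is generated by $b$ elements. Since $\Lambda$ is a principal ideal domain, so is each of its submodules. A direct sum of $d_i$ copies of $\cla^{R_i}$ needs at least $d_i$ generators, and hence $d_i\le b$.

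By Lemma~\ref{lem:kernel}(1), the restriction of $\phi^+$ to the boundary is a metabelian representation with kernel submodule $Q$. By Theorem~\ref{thm:count}(2), at least $N-nb$ constraints are violated. Using Theorem~\ref{thm:rho}(3), Theorem~\ref{thm:count}(1) and the inequality $B\le\theta/2$, we obtain
\[
2b\ \ge\ \rho(M_{NK},\phi^+)\ \ge\ (N-nb)\theta-NB\ \ge\ \Bigl(\frac N2-nb\Bigr)\theta .
\]
Since $\theta\ge2$, this gives $b\ge N/2-nb$, which is the required bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Given a hypergraph $H$ on $n$ vertices, compute a diagram of $K=K(H,2B)$, and let $c_1\ge1$ be its number of crossings. Put
\[
N=\bigl((4n+4)c_1\bigr)^{\lceil1/\varepsilon\rceil},
\]
and output the diagram of $NK$ with $c=Nc_1$ crossings. Since $B=O(n^2)$ and $\varepsilon$ is fixed, this takes polynomial time by Lemma~\ref{lem:time}.

If $H$ has a proper coloring, then $NK$ is ribbon and smoothly doubly slice by Proposition~\ref{prop:ribbon}, because both properties are preserved by connected sum. Suppose that $H$ has no proper coloring. By Theorem~\ref{thm:genus} and Lemma~\ref{lem:beta}, no positive multiple of $K$ is topologically slice, so $NK$ has infinite order. Moreover $N^\varepsilon\ge(4n+4)c_1$, and therefore
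\[
\gtop(NK)\ \ge\ \frac{N}{4n+4}\ \ge\ N^{1-\varepsilon}c_1\ \ge\ c^{1-\varepsilon}.
\]
The theorem now follows from Theorem~\ref{thm:lovasz}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:problems}]
The statements about knots follow from Theorem~\ref{main}; for (2), take the second knot to be the unknot.

For (3) and (4), let $K=K(H,2B)$. A triangulation of $M_K$ can be computed from a diagram of $K$ in polynomial time, by triangulating the exterior as in \cite{hlp99} and filling along the longitude. If $H$ has a proper coloring, then $K$ bounds a smooth disk in a hemisphere of $S^4$. The boundary of the disk exterior is a smoothly embedded copy of $M_K$. Removing from this exterior a neighborhood of a meridian, pushed into the interior, gives a smooth homology cobordism from $M_K$ to $S^1\times S^2$. If $H$ has no proper coloring, then $\beta(K)>0$ by Theorem~\ref{thm:genus}. By Lemma~\ref{lem:beta}, there is then no such embedding or homology cobordism, even topologically.
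\end{proof}

\section{Examples of genus one}\label{sec:examples}

In this section we prove Theorem~\ref{thm:deep}. We place $K(H,k)$ inside an iterated satellite, and show that Theorem~\ref{thm:count} still applies to it through a higher-order representation.

Let $\eta$ be an unknotted curve in the complement of $F_1$ that encircles each of the two bands once. Its class in $\cla^{R_1}$ is a sum of generators of the two summands in \eqref{eq:split}, so it generates $\cla^{R_1}$. The knot $R_1$ is ribbon, since the core of either band is an unknot with zero framing.

Fix $h\ge1$. For a hypergraph $H$, define
\[
K_0=K\bigl(H,(h+2)B\bigr),\qquad K_j=R_1(\eta;K_{j-1})\quad\text{for }1\le j\le h.
\]
For this choice of $k$ we have $\theta>(h+1)B$.

\begin{lem}\label{lem:properties}
The knot $K_h$ has the following properties.
\begin{enumerate}
\item A diagram of $K_h$ can be computed from $H$ in polynomial time.
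\item It has genus one and Alexander polynomial $2t^2-5t+2$.
\item It is $(h)$--solvable.
\item If $H$ has a proper coloring, then it is ribbon.
\end{enumerate}
\end{lem}

\begin{proof}
Each infection ties four strands into the preceding knot, so it multiplies the size of the diagram by at most a constant. This and Lemma~\ref{lem:time} give (1). Since $\eta$ misses $F_1$, the knot $K_h$ bounds a genus one surface with the Seifert matrix of $F_1$, which gives (2).

The knot $K_0$ is algebraically slice, so it has Arf invariant zero and is $(0)$--solvable \cite{cot03}. Infecting a slice knot by a $(j)$--solvable knot, along a curve that has linking number zero with it, produces a $(j+1)$--solvable knot \cite{cot04, chl09}. This gives (3). Finally, (4) follows from Proposition~\ref{prop:ribbon}, since infecting a ribbon knot by a ribbon knot produces a ribbon knot.
\end{proof}

By Theorem~\ref{thm:lovasz} and Lemma~\ref{lem:properties}, Theorem~\ref{thm:deep} is a consequence of the following.

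\begin{thm}\label{thm:nonslice}
If $H$ has no proper coloring, then $K_h$ is not topologically slice in any rational homology 4--ball.
\end{thm}

\begin{proof}
Suppose that it is, and let $V$ be the exterior of the slice disk. Then $\partial V=M_{K_h}$, we have $b_2(V)=0$, and the meridian is nonzero in $H_1(V;\bbq)$.

Let $M_0=M_{K_0}$, and let $M_1,\ldots,M_h$ be copies of $M_{R_1}$. Denote the meridian in $M_j$ by $\mu_j$. We construct 4--manifolds $Z_j$ whose boundary consists of $M_0,\ldots,M_j$, up to orientation, and a top component $M_{K_j}$. Let $Z_0=M_0\times[0,1]$. Given $Z_{j-1}$, form $Z_j$ by attaching $M_j\times[0,1]$, identifying a tubular neighborhood of $\eta$ in $M_j\times\{1\}$ with the surgery solid torus in $M_{K_{j-1}}$. We use the identification that matches the longitude of $\eta$ with the meridian of $K_{j-1}$, so the new top component is $M_{K_j}$.

In $Z_j$, the curve $\eta\subset M_j$ is freely homotopic to $\mu_{j-1}^{\pm1}$, and the meridian of $K_j$ is freely homotopic to $\mu_j$. By induction, $\pi_1(Z_j)$ is normally generated by $\mu_j$, and $H_1(Z_j)$ is infinite cyclic. Let
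\[
Z=Z_h\cup_{M_{K_h}}V.
\]
Its boundary consists of $M_0,\ldots,M_h$, and $\mu_h$ is nonzero in $H_1(Z;\bbq)\cong H_1(V;\bbq)$. By Lemma~\ref{lem:form} below, the intersection form of $Z$ is zero for every PTFA coefficient system.

Let $\phi_0$ be the projection of $\pi_1(Z)$ onto $H_1(Z)$ modulo torsion. Define $\phi_{l+1}=\phi_l^+$ for $l\ge0$, and let $\G_l$ be the target of $\phi_l$. We claim that for $0\le j\le h$, the restriction of $\phi_{h-j}$ to $\pi_1(M_j)$ has nontrivial abelian image.

This is clear for $j=h$. Suppose that it holds for some $j\ge1$, and put $l=h-j$. By Lemma~\ref{lem:kernel}(1) and (2), the restriction of $\phi_{l+1}$ to $\pi_1(M_j)$ is a metabelian representation whose kernel submodule $Q$ satisfies $Q\subset Q^\perp$. The Blanchfield form is nonsingular, so $Q\ne\cla^{R_1}$. Since $\eta$ generates $\cla^{R_1}$, it follows that $\phi_{l+1}(\eta)\ne1$. On the other hand, $\eta$ is null-homologous in $M_j$, so $\phi_l(\eta)=1$. Thus $\phi_{l+1}(\eta)$ is a nontrivial element of the abelian normal subgroup $\ker(\G_{l+1}\to\G_l)$. The same is then true of $\phi_{l+1}(\mu_{j-1})$. As $\mu_{j-1}$ normally generates $\pi_1(M_{j-1})$, the claim holds for $j-1$.

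Now take $j=0$ and apply Lemma~\ref{lem:kernel} once more. The restriction of $\phi_{h+1}$ to $\pi_1(M_0)$ is a metabelian representation whose kernel submodule $Q\subset\cla^{K_0}$ satisfies $Q\subset Q^\perp$. In particular, $Q$ contains none of the nonsingular summands $\cla_{i,1}$. Theorem~\ref{thm:count} with $N=1$ gives
\[
\rho(M_{K_0},\phi_{h+1})\ \ge\ \theta-B\ >\ hB.
\]
However, by Theorem~\ref{thm:rho}(1), the $\rho$--invariants of the components of $\partial Z$ add up to zero. The knot $R_1$ has a diagram with at most $r$ crossings, so Theorem~\ref{thm:rho}(4) gives
\[
|\rho(M_{K_0},\phi_{h+1})|\ \le\ \sum_{j=1}^h|\rho(M_j,\phi_{h+1})|\ \le\ hB.
\]
This is a contradiction.
\end{proof}

\begin{lem}\label{lem:form}
Let $Z$ be the 4--manifold in the proof of Theorem~\ref{thm:nonslice}. For every homomorphism $\phi$ from $\pi_1(Z)$ to a PTFA group, including the trivial group, the intersection form on $H_2(Z;\clk)$ is zero.
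\end{lem}

\begin{proof}
The manifold $Z$ is built in $h+1$ steps. In each step, a new piece is glued to some $Z_j$ along a 3--manifold $Y$, which is either a solid torus or $M_{K_h}$. In both cases $H_1(Y)$ is infinite cyclic, generated by $\mu_j$.

We claim that $H_1(Y;\clk)\to H_1(Z_j;\clk)$ is injective. If $\phi(\mu_j)\ne1$, then $H_1(Y;\clk)=0$; this is clear for the solid torus, and it is Theorem~\ref{thm:rho}(2) for $M_{K_h}$. If $\phi(\mu_j)=1$, then $\phi$ is trivial on $\pi_1(Z_j)$, and the claim holds because $H_1(Y)\to H_1(Z_j)$ is an isomorphism.

By the Mayer--Vietoris sequence, $H_2(Z;\clk)$ is therefore generated by the images of $H_2(V;\clk)$ and of the modules $H_2(M_j\times[0,1];\clk)$. The first of these is zero by Theorem~\ref{thm:rho}(3). The others are carried by $\partial Z$. So every class in $H_2(Z;\clk)$ comes from the boundary, and the intersection form is zero.
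\end{proof}

\end{document}
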